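# Global regularity for the Yang–Mills–Higgs equations in anisotropic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Yang–Mills–Higgs equations on $\mathbb R^{1+3}$ with an arbitrary constant, symmetric, positive-definite constitutive law for the gauge field and an arbitrary constant speed tensor for the scalar field. We prove that smooth data of any size give global smooth solutions. This extends the theorem of Eardley and Moncrief to systems without Lorentz invariance, including (i) the abelian Higgs and Maxwell–Klein–Gordon systems with two different speeds, and (ii) Yang–Mills fields in birefringent media, where the characteristic surface is non-convex and singular. The proof rests on a null condition that involves only the group velocities of the interacting waves.

## 1 Introduction

### 1.1 The Yang–Mills–Higgs equations in a medium

Let $G$ be a compact Lie group whose Lie algebra $\mathfrak g$ carries an invariant inner product. Let $G$ act orthogonally on a finite-dimensional real space $W$, possibly $\{0\}$. Define $J:W\times W\to\mathfrak g$ by $\langle J(\phi,\phi'),b\rangle=\langle b\phi,\phi'\rangle$ for all $b\in\mathfrak g$. Let $\mathcal V:W\to[0,\infty)$ be an invariant polynomial of degree at most four, and fix $\phi_\infty$ with $\mathcal V(\phi_\infty)=0$.

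Greek indices run from $0$ to $3$, spatial indices $j,k,l$ from $1$ to $3$, and repeated indices of these kinds are summed. The unknowns are a $\mathfrak g$-valued potential $A_\alpha$ and a $W$-valued field $\phi$. We write $\nabla_\alpha=\partial_\alpha+A_\alpha$ for the covariant derivative, with $A_\alpha$ acting on $\mathfrak g$ by the bracket, and $F_{\alpha\beta}=[\nabla_\alpha,\nabla_\beta]$. Throughout, $\nabla=(\nabla_1,\nabla_2,\nabla_3)$ is covariant; the ordinary spatial gradient and Laplacian are $\partial_x$ and $\Delta$.

The medium consists of two constant, real, symmetric, positive-definite matrices, $\mathsf M$ of size $6$ and $\mathsf a$ of size $3$. Set
$$
\begin{gathered}
E_j=F_{j0},\qquad B=(F_{23},F_{31},F_{12}),\qquad (D,B)=\mathsf M(E,H),\\
\pi=\nabla_0\phi,\qquad P=-\nabla\phi,\qquad \psi=\mathsf aP .
\end{gathered}\tag{1.1}
$$
The third relation determines $D$ and $H$ from $E$ and $B$. The field equations are
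$$
\nabla_0D-\nabla\times H=-J(\phi,\psi),\qquad \nabla_0\pi+\nabla\cdot\psi=-\mathcal V'(\phi),\qquad \nabla\cdot D=J(\phi,\pi). \tag{1.2}
$$
They are the Euler–Lagrange equations of $\frac12\big(\langle E,D\rangle-\langle H,B\rangle+|\pi|^2-\langle\psi,P\rangle\big)-\mathcal V(\phi)$. The last of them is the Gauss constraint. The definitions (1.1) also imply
$$
\nabla_0B+\nabla\times E=0,\qquad \nabla_0P+\nabla\pi=E\phi,\qquad \nabla\cdot B=0,\qquad \nabla\times P=-B\phi . \tag{1.3}
$$
The usual equations on Minkowski space correspond to $\mathsf M=\mathsf I$ and $\mathsf a=\mathsf I$.

### 1.2 Statement of the main result

**Notation.** Let $U=(E,H,\pi,\psi)$ and $\mathsf L^0=\operatorname{diag}(\mathsf M,1,\mathsf a^{-1})$. The conserved energy and its first-order analogue are the gauge-invariant quantities
$$
\mathcal E_0=\int_{\mathbb R^3}\Big(\tfrac12\langle \mathsf L^0U,U\rangle+\mathcal V(\phi)\Big),\qquad \mathcal E_1(t)=\int_{\mathbb R^3}\langle \mathsf L^0\nabla_jU,\nabla_jU\rangle .
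$$
We write $H^\infty=\bigcap_mH^m(\mathbb R^3)$. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $G$, $W$, $\mathsf M$ and $\mathsf a$. In §5 they may also depend on $\mathcal V$, $\phi_\infty$ and $\mathcal E_0$.

**Theorem 1.1 (Global regularity for large data).** *Let $A_j(0)$, $E(0)$, $\phi(0)-\phi_\infty$ and $\pi(0)$ belong to $H^\infty$ and satisfy the Gauss constraint. Then, in the temporal gauge $A_0=0$, the system (1.1)–(1.2) has a unique solution with these data and with $A_j,\ \phi-\phi_\infty\in C^\infty(\mathbb R;H^\infty)$. Moreover,*
$$
\sqrt{\log\big(2+\mathcal E_1(t)\big)}\le\sqrt{\log\big(2+\mathcal E_1(0)\big)}+C(1+|t|)\qquad\text{for all }t\in\mathbb R, \tag{1.4}
$$
*where $C$ depends on the data only through $\mathcal E_0$.*

### 1.3 Examples of $\mathsf M$ and $\mathsf a$

**Example 1.2 (The abelian Higgs model with two speeds).** Take $G=U(1)$, $W=\mathbb C$, $\mathsf M=\mathsf I$, $\mathsf a=c^2\mathsf I$ with any $c>0$, and $\mathcal V=\frac14(1-|\phi|^2)^2$. This couples Maxwell's equations to
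$$\nabla_0^2\phi-c^2\nabla_j\nabla_j\phi=(1-|\phi|^2)\phi .$$
The choice $\mathcal V=\frac12m^2|\phi|^2$ gives the Maxwell–Klein–Gordon system with two speeds.

**Example 1.3 (Birefringent media).** Take $\mathsf M=\operatorname{diag}(\epsilon,\mu)$. If $\epsilon\mu^{-1}$ has three distinct eigenvalues, the slowness surface is Fresnel's quartic. It has four conical points, and its Gaussian curvature changes sign.

**Example 1.4 (General quadratic Lagrangians).** Take $W=\{0\}$. Every constant-coefficient Lagrangian $-\frac14\kappa^{\alpha\beta\gamma\delta}\langle F_{\alpha\beta},F_{\gamma\delta}\rangle$ with positive-definite energy density is of the form above. Such Lagrangians appear in the CPT-even gauge sector of the Standard-Model Extension [7].

### 1.4 Discussion of Theorem 1.1 and its novelty

#### 1.4.1 Results with a single light cone

On Minkowski space, global regularity for large data is due to Eardley and Moncrief [8]. They represent the curvature by an integral over the backward light cone and control it by the energy flux through that cone. This approach extends to Lorentzian manifolds [6]. Klainerman and Machedon [11, 12] proved global well-posedness in the energy space, using the Coulomb gauge and bilinear estimates for null forms; see also [10, 15]. In all these results, every field propagates along the null cones of one metric.

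#### 1.4.2 Results with several speeds

The global results that we know for related three-dimensional systems with several speeds concern small data. They include those of Liess for crystal optics [13], Sideris and Tu for wave equations [18], Germain for Klein–Gordon equations [9], and Anderson for anisotropic wave systems [1]. Ozawa, Tsutaya and Tsutsumi [16] used the difference of speeds to obtain bilinear estimates at the energy level for the Klein–Gordon–Zakharov system. To the best of our knowledge, global regularity for large data was open both in Example 1.2 with $c\ne1$ and in Example 1.3 with non-abelian $G$.

The arguments of §1.4.1 meet two obstacles here.

- Dispersion is weaker in biaxial media, and so are the Strichartz estimates; see [17].
- The classical null forms cancel interactions between parallel waves, whereas non-parallel waves can now resonate. In Example 1.2 with $c<1$, two scalar waves of equal frequency meeting at the angle $2\arccos c$ are resonant with an electromagnetic wave.

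Theorem 1.1 does not assert well-posedness in the energy space, and we do not claim that (1.4) is sharp.

#### 1.4.3 Overview of the proof

The starting point is the classical fact that the fields $E$ and $H$ of a plane wave are orthogonal to its group velocity (see the chapter on crystal optics in [3]). We deduce in §2 that the coupling between three waves vanishes when their group velocities coincide. We also show that, for a resonant triple of non-parallel waves, it vanishes as soon as the two incoming velocities coincide.

A difference of group velocities is also the Jacobian in the usual Cauchy–Schwarz proof of bilinear $L^2$ estimates. In §3 this gives a bilinear estimate in a Besov version of Bourgain's spaces [4], with no use of dispersive estimates.

In §4 we work in Uhlenbeck's local Coulomb gauge [19], as in [12]. We control the solution on space-time cubes of side comparable to $1/\log\mathcal E_1$. In §5 we insert this control into the identity for $\mathcal E_1'$. The logarithmic loss is harmless, as in the argument of Brezis and Gallouët [5].

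## 2 Identities and the null condition

### 2.1 The equations in first-order form

For $\nu=(\nu_0,\nu')\in\mathbb R^{1+3}$, define the symmetric $10\times10$ matrix $\mathsf L(\nu)=\nu_\alpha\mathsf L^\alpha$ by
$$
\mathsf L(\nu)U=\big(\nu_0D-\nu'\times H,\ \ \nu_0B+\nu'\times E,\ \ \nu_0\pi+\nu'\cdot\psi,\ \ \nu_0P+\nu'\pi\big).
$$
Here and below $D$, $B$, $P$ and $F_{\alpha\beta}$ are regarded as linear functions of $U$ through (1.1). Let $\mathcal A=(A_0,\dots,A_3,\phi)$, and define
$$
\begin{gathered}
\mathcal S(\mathcal A)U=\mathsf L^\alpha A_\alpha U+\big(J(\phi,\psi),0,0,-E\phi\big),\\
\mathcal F_j(U)=(F_{0j},\dots,F_{3j},P_j),\qquad Q_j(u,w)=\mathcal S(\mathcal F_j(u))w .
\end{gathered}
$$
The map $\mathcal S(\mathcal A)$ is skew-symmetric and linear in $\mathcal A$. The evolution equations in (1.2)–(1.3) become
$$
\mathsf L(\partial)U+\mathcal S(\mathcal A)U=f,\qquad f=(0,0,-\mathcal V'(\phi),0). \tag{2.1}
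$$
Commuting with $\nabla_j$ gives
$$
\big(\mathsf L(\partial)+\mathcal S(\mathcal A)\big)\nabla_jU=Q_j(U,U)+\nabla_jf , \tag{2.2}
$$
and hence
$$
\tfrac12\mathcal E_1'=\int_{\mathbb R^3}\big\langle\nabla_jU,\ Q_j(U,U)+\nabla_jf\big\rangle . \tag{2.3}
$$
If $\partial_jA_j=0$, then applying $\partial_j$ to the definitions of $F_{\alpha j}$ and $P_j$ gives
$$
\Delta\mathcal A=-\partial_j\big(\mathcal F_j(U)+A_j\mathcal A\big). \tag{2.4}
$$
Thus the same forms $Q_j$ govern both (2.3) and the quadratic part of (2.1) in the Coulomb gauge.

### 2.2 The identities for a plane wave

A *mode* is a triple $(\xi,\omega,e)$, with $\xi\in\mathbb R^3\setminus\{0\}$, $\omega\in\mathbb R\setminus\{0\}$ and $e=(E,H,\pi,\psi)\in\mathbb R^{10}$, such that
$$
\mathsf L(-\omega,\xi)e=0,\qquad e\cdot\mathsf L^0e=1 .
$$
We require that either $(\pi,\psi)=0$ (a *gauge mode*), or $(E,H)=0$ and $\pi>0$ (a *scalar mode*). The slowness of the mode is $p=\xi/\omega$, and its velocity is $v=(e\cdot\mathsf L^ke)_{k=1}^3$. The matrix $\mathsf L(0,\xi)$ has rank six for every $\xi\ne0$. Therefore $|\omega|\sim|\xi|$, and $e$, $p$, $v$ are bounded.

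**Lemma 2.1 (Ray identities).** *Every mode satisfies $p\cdot v=1$. A scalar mode satisfies $v=\mathsf ap$ and $(\pi,\psi,P)=(1,v,p)/\sqrt2$. A gauge mode satisfies*
$$
v=2E\times H,\qquad p=2D\times B,\qquad E=-v\times B,\qquad H=v\times D, \tag{2.5}
$$
*and, for every $\nu$,*
$$
\mathsf L(\nu)e=(\nu_0+\nu'\cdot v)\,\mathsf L^0e-\big((\nu'\cdot D)v,\ (\nu'\cdot B)v,\ 0,\ 0\big). \tag{2.6}
$$
*For a gauge mode and each $j$, the covector $\nu_\alpha=F_{\alpha j}(e)$ satisfies $\nu_0+\nu'\cdot v=0$.*

*Proof.* The equation $e\cdot\mathsf L(-1,p)e=0$ says that $p\cdot v=1$. For a scalar mode, $P=p\pi$ and $\pi=p\cdot\psi$. So $p\cdot\mathsf ap=1$, $2\pi^2=1$ and $v=2\pi\psi=\mathsf ap$.

For a gauge mode, $v=2E\times H$ by definition, and $D=-p\times H$, $B=p\times E$. Expanding the triple products $D\times B$, $v\times B$ and $v\times D$ gives (2.5). Substituting (2.5) into $\nu'\times H$ and $\nu'\times E$ gives (2.6). Finally, $F_{0j}+v_kF_{kj}=-(E+v\times B)_j=0$. ∎

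### 2.3 The interaction of three plane waves

In this subsection and in §3, the subscripts $1,2,3$ label three modes. Let $b_1,b_2$ lie in $\mathfrak g$ or $W$, according to the types of modes 1 and 2. Let $\mathfrak m$ be the least number such that
$$
\big|e_3\cdot Q_j(b_1e_1,b_2e_2)\big|\le\mathfrak m\,|b_1||b_2|\qquad\text{for all }j,b_1,b_2 .
$$
Clearly $\mathfrak m\lesssim1$. Set
$$
\theta=|v_1-v_2|,\qquad q=p_1-p_2,\qquad\Omega=\omega_1+\omega_2-\omega_3 .
$$

**Lemma 2.2 (Null condition).**

*(i) For $i=1$ and for $i=2$, $\ \mathfrak m\lesssim\theta+|v_i-v_3|$.*

*(ii) If $\xi_3=\xi_1+\xi_2$, then*
$$|q|^2\,\mathfrak m^2\lesssim\kappa:=\theta+\frac{|\Omega|}{\min(|\xi_1|,|\xi_2|)} .$$

*Proof.* Only four combinations of types give $\mathfrak m\ne0$. When mode 1 is a gauge mode, let $\nu_\alpha=F_{\alpha j}(e_1)$, so that $\nu_0=-\nu'\cdot v_1$. By Lemma 2.1, the interaction is a bounded multiple of the following coefficient.

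| Types of modes 1, 2, 3 | Coefficient |
|---|---|
| gauge, gauge, gauge | $\nu'\cdot(v_2-v_1)\,e_3\cdot\mathsf L^0e_2-(\nu'\cdot D_2)(v_2\cdot E_3)-(\nu'\cdot B_2)(v_2\cdot H_3)$ |
| gauge, scalar, scalar | $\nu'\cdot(v_2+v_3)-(\nu'\cdot v_1)(1+p_2\cdot v_3)$ |
| scalar, gauge, scalar | $E_2\cdot v_3$ |
| scalar, scalar, gauge | $v_2\cdot E_3$ |

Part (i) follows, since $p\cdot v=1$ and $v\cdot E=v\cdot H=0$ for each mode. We prove (ii) in three cases.

*Case 1: modes 1 and 2 are scalar.* Then $|q|=|\mathsf a^{-1}(v_1-v_2)|\lesssim\theta$, which suffices.

*Case 2: one of modes 1, 2 is a gauge mode, labelled $\mathrm g$, and the other is scalar, labelled $\mathrm s$.* Mode 3 is scalar, so
$$
\tfrac12\omega_3\,(v_3-v_{\rm s})\cdot\mathsf a^{-1}(v_3-v_{\rm s})=\omega_3-\xi_3\cdot v_{\rm s}=\xi_{\rm g}\cdot(v_{\rm g}-v_{\rm s})-\Omega .
$$
Also $\omega_{\rm g}(p_{\rm g}-p_{\rm s})=\xi_3-(\omega_3+\Omega)p_{\rm s}$, so $|\xi_{\rm g}||q|\lesssim|\xi_3|+|\Omega|$. Together these give $|q|\,|v_3-v_{\rm s}|^2\lesssim\kappa$, and (ii) follows from (i).

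*Case 3: all three modes are gauge modes.* Let
$$
z=\begin{pmatrix}v_2\cdot E_3\\ v_2\cdot H_3\end{pmatrix},\qquad \mathsf R=\begin{pmatrix}q\cdot D_1&q\cdot B_1\\ q\cdot D_2&q\cdot B_2\end{pmatrix}.
$$
Since $\mathfrak m\lesssim\theta+|z|$, it is enough to show that $|q|^2|z|\lesssim\kappa$.

The three mode equations and the symmetry of $\mathsf L$ give
$$
\omega_1\,e_3\cdot\mathsf L(-1,p_1)e_2=-\Omega\,e_3\cdot\mathsf L^0e_2,
$$
and the same identity with 1 and 2 exchanged. Expand the left-hand sides by (2.6). Both $p_1\cdot v_2-1$ and $p_2\cdot v_1-1$ are $O(\theta)$, and $p_i$ is orthogonal to $D_i$ and $B_i$. We obtain
$$|\mathsf Rz|\lesssim\kappa. \tag{2.7}$$

We now bound $\mathsf R$ from below. Given a unit vector $\alpha\in\mathbb R^2$, let $e=\alpha_1e_1+\alpha_2e_2$, with associated fields $E,H,D,B$. Then $\mathsf R^{T}\alpha=(q\cdot D,q\cdot B)$. By (2.5), $E=-v_2\times B+O(\theta)$ and $H=v_2\times D+O(\theta)$. Hence
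$$
|e|^2\sim E\cdot D+H\cdot B=2\det(v_2,D,B)+O(\theta|e|).
$$
Moreover $q\cdot v_2=O(\theta)$, and
$$
\det(v_2,D,B)\,q=(q\cdot v_2)\,D\times B+(q\cdot D)\,B\times v_2+(q\cdot B)\,v_2\times D .
$$
It follows that $|q||e|\lesssim\theta+|\mathsf R^T\alpha|$. On the other hand,
$$
e\cdot\mathsf L^0e\ge1-|e_1\cdot\mathsf L^0e_2|\gtrsim\min_\pm|e_1\pm e_2|^2\gtrsim|q|^2,
$$
because $p=2D\times B$ is an even, locally Lipschitz function of the polarisation vector. Thus $|q|^2\lesssim\theta+|\mathsf R^T\alpha|$ for every unit $\alpha$. Since $\mathsf R$ and $\mathsf R^T$ have the same singular values, $|q|^2|z|\lesssim\theta|z|+|\mathsf Rz|$. Now (2.7) completes the proof. ∎

## 3 The bilinear estimate

### 3.1 Function spaces

For each $\xi\ne0$, choose six $\mathsf L^0$-orthonormal modes $(\xi,\omega_a(\xi),e_a(\xi))$, with the $\omega_a$ in increasing order within each type. We take $e_a$ Borel measurable and positively homogeneous of degree zero. The functions $\omega_a$ are Lipschitz and semialgebraic. Their multiplicities are locally constant outside a null set, where first-order perturbation theory gives $\partial_\xi\omega_a=v_a$.

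Let $\Pi$ be the spatial Fourier multiplier with symbol $\sum_ae_ae_a^T\mathsf L^0$. Since $\mathsf L(0,\xi)$ has constant rank, this symbol is smooth for $\xi\neq0$.

The letters $N$ and $\sigma$ range over $\{1,2,4,\dots\}$. We write $u_N$ for the part of $u$ with $N\le1+|\xi|<2N$, and
$$\Sigma_{a,\sigma}=\{(\tau,\xi):\ \sigma\le1+|\tau+\omega_a(\xi)|<2\sigma\}.$$
Using the space-time Fourier transform, define the seminorms
$$
\|u\|_X=\sum_{a,\sigma}\sigma^{1/2}\|e_a\cdot\mathsf L^0\hat u\|_{L^2(\Sigma_{a,\sigma})},\qquad
\|g\|_Y=\sum_{a,\sigma}\sigma^{-1/2}\|e_a\cdot\hat g\|_{L^2(\Sigma_{a,\sigma})},
$$
$$
\|u\|_{X^s}^2=\sum_NN^{2s}\|u_N\|_X^2,\qquad\|g\|_{Y^s}^2=\sum_NN^{2s}\|g_N\|_Y^2,\qquad\|u\|_Z=\sum_N\|u_N\|_X .
$$
These are invariant under translations, and change by a bounded factor under dilation by $2$. Since $e_a\cdot\mathsf L(\tau,\xi)\hat u=(\tau+\omega_a)\,e_a\cdot\mathsf L^0\hat u$, we have
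$$
\|u\|_{X^s}\lesssim\|u\|_{L^2_tH^s_x}+\|\mathsf L(\partial)u\|_{Y^s},\qquad\|g\|_{Y^s}\lesssim\|g\|_{L^2_tH^s_x}. \tag{3.1}
$$
Uniformly over time intervals $I$,
$$
\Big|\int_I\!\int_{\mathbb R^3}\langle\Pi u,g\rangle\Big|\lesssim\|u\|_X\|g\|_Y . \tag{3.2}
$$
To see this, let $\tilde u$ be the spatial Fourier transform of $u$, and let $b(t)=e^{it\omega_a}\,e_a\cdot\mathsf L^0\tilde u(t)$. The norm of $b$ in $B^{1/2}_{2,1}(\mathbb R;L^2)$, and hence in $L^\infty_tL^2$, is $\lesssim\|u\|_X$. It follows that $\|(1_Ib)(\cdot+h)-1_Ib\|_{L^2}\lesssim|h|^{1/2}\|u\|_X$. So the part of $1_Ib$ with $1+|\tau|\sim\sigma$ has $L^2$ norm $\lesssim\sigma^{-1/2}\|u\|_X$, and (3.2) follows from Plancherel's theorem.

### 3.2 Statement and proof of the estimate

**Lemma 3.1 (Level sets).** *Let $\xi_*\in\mathbb R^3$ and $\Phi(\xi)=\omega_a(\xi)\pm\omega_b(\xi_*\mp\xi)$. Let $R$ be a rectangular box, in any orientation, with sides $\ell_1\ge\ell_2\ge\ell_3$. For every interval $I$,*
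$$\int_R|\partial_\xi\Phi|\,1_{\{\Phi\in I\}}\,d\xi\lesssim\ell_1\ell_2|I| .$$

*Proof.* The intersections of the level sets of $\Phi$ with straight lines form a semialgebraic family, parametrised by $\xi_*$, the line and the level. They therefore have a uniformly bounded number of connected components [2, §9.3]. On a given line, only countably many levels contain an interval. By the one-dimensional area formula, $\int|\Phi'|1_{\{\Phi\in I\}}\lesssim|I|$ along every line. Apply this in the directions of the three edges of $R$, and use Fubini's theorem. ∎

**Proposition 3.2 (Bilinear estimate).** *For all $N_1,N_2$,*
$$
\|Q_j(\Pi u_{N_1},\Pi w_{N_2})\|_Y\lesssim\min(N_1,N_2)\,\|u_{N_1}\|_X\|w_{N_2}\|_X .
$$

*Proof.* Let $K=\min(N_1,N_2)=N_n$, with $n\in\{1,2\}$. For $i=1,2,3$, let $g_i\ge0$ be supported in $\Sigma_{a_i,\sigma_i}$, with $\|g_i\|_{L^2}=\sigma_i^{-1/2}$. For $i=1,2$ assume also that $N_i\le1+|\xi|<2N_i$ on the support of $g_i$. Write $\zeta_i=(\tau_i,\xi_i)$ and $\zeta_3=\zeta_1+\zeta_2$. For a weight $\mathfrak w$ depending on the three modes, set
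$$
\mathcal I(\mathfrak w)=\iint\mathfrak w\;g_1(\zeta_1)g_2(\zeta_2)g_3(\zeta_3)\,d\zeta_1\,d\zeta_2 .
$$
We shall prove that
$$
\mathcal I(\mathfrak m)\lesssim K\cdot\begin{cases}(K/\sigma_3)^{1/2}&\text{if }\sigma_3>K,\\ h^{1/8}&\text{if }\sigma_3\le K,\end{cases}\qquad h:=\sigma_3^{-1/2}+\frac{\sigma_3}K. \tag{3.3}
$$
The sum of the right-hand side over dyadic $\sigma_3$ is $O(K)$. The proposition then follows by duality in $L^2(\Sigma_{a_3,\sigma_3})$ and summation over $\sigma_1,\sigma_2$ and the $a_i$.

*Step 1: two Cauchy–Schwarz bounds.* We claim that, if $\{i,k,l\}=\{1,2,3\}$ and $0<\beta\le2$, then
$$
\mathcal I\big(|v_i-v_k|^{1/2}\big)\lesssim K\sigma_l^{-1/2},\qquad
\mathcal I\big(|v_n-v_3|^{1/2}1_{\{|q|\le\beta\}}\big)\lesssim K\beta^{1/2}. \tag{3.4}
$$
For the first bound, order the pair so that $i\in\{1,2\}$, with $i=n$ if $l\ne n$. We may assume that $\xi_i$ lies in a cube of side $4K$. If $i=n$ this is automatic. Otherwise $l=n$; we then split $g_i$ into such cubes, restrict $g_3$ to the concentric cubes of side $8K$, and sum by Cauchy–Schwarz.

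Fix $\zeta_l$. The supports of $g_i$ and $g_k$ confine $\tau_i$, for given $\xi_i$, to a set of measure $O(\min(\sigma_i,\sigma_k))$. They also confine $\Phi(\xi_i)$ to an interval of length $O(\max(\sigma_i,\sigma_k))$, where $\Phi$ is as in Lemma 3.1 and $\partial_\xi\Phi=v_i-v_k$. Integrating over these supports,
$$\int|v_i-v_k|\,d\zeta_i\lesssim K^2\sigma_i\sigma_k .$$
Cauchy–Schwarz in $\zeta_i$ and then in $\zeta_l$ gives the first bound.

For the second bound take $i=n$ and $k=3$. If $|q|\le\beta$, then $\xi_n=\omega_np_n$ lies within $O(\beta K)$ of the fixed line $\mathbb R\xi_l$. Lemma 3.1 then applies with $\ell_1\ell_2\lesssim\beta K^2$.

*Step 2: the case $\sigma_3>K$.* We have $\|g_n\|_{L^1}\lesssim K^{3/2}$. Young's inequality gives $\mathcal I(1)\lesssim K^{3/2}\sigma_3^{-1/2}$.

*Step 3: the case $\sigma_3\le K$ and $\sigma_3\le\max(\sigma_1,\sigma_2)$.* Write $\{i,l\}=\{1,2\}$ with $\sigma_l\ge\sigma_3$. By Lemma 2.2(i), $\mathfrak m\lesssim\theta^{1/2}+|v_i-v_3|^{1/2}$. So (3.4) gives $\mathcal I(\mathfrak m)\lesssim K\sigma_3^{-1/2}\lesssim Kh^{1/8}$.

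*Step 4: the case $\max(\sigma_1,\sigma_2)<\sigma_3\le K$.* Now $K\ge2$, so $|\xi_1|,|\xi_2|\ge K/2$. Also $|\Omega|\lesssim\sigma_3$. We claim that
$$
\mathfrak m\lesssim\sigma_3^{1/4}\theta^{1/2}+\big(h^{1/8}+1_{\{|q|\le h^{1/4}\}}\big)|v_n-v_3|^{1/2}. \tag{3.5}
$$
If $\theta\ge\sigma_3^{-1/2}$, the first term is at least one. If $|q|\le h^{1/4}$, then (3.5) follows from Lemma 2.2(i). In the remaining case Lemma 2.2(ii) gives $\mathfrak m\lesssim h^{1/4}$. Hence $\mathfrak m\lesssim h^{1/8}\mathfrak m^{1/2}$, and we use part (i) again.

By (3.4) and (3.5), $\mathcal I(\mathfrak m)\lesssim K(\sigma_3^{-1/4}+h^{1/8})\lesssim Kh^{1/8}$. This proves (3.3). ∎

In view of (2.4), we define
$$\mathcal Tu=-\sum_{N\ge2}\Delta^{-1}\partial_j\mathcal F_j(\Pi u_N).$$

**Corollary 3.3 (Summed estimates).** *Let $u,w\in C_c^\infty(\mathbb R^4)$, let $s\in\{0,2/3\}$, and let $I$ be an interval. Then*
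$$
\|\mathcal S(\mathcal Tu)\Pi w\|_{Y^s}\lesssim\|u\|_Z\|w\|_{X^s}, \tag{3.6}
$$
$$
\Big|\int_I\!\int_{\mathbb R^3}\big\langle\partial_j\Pi u,Q_j(\Pi w,\Pi w)\big\rangle\Big|\lesssim\|u\|_{X^{2/3}}\|w\|_{X^{2/3}}^2 . \tag{3.7}
$$

*Proof.* By Proposition 3.2, the contribution of $(u_{N_1},w_{N_2})$ to $\mathcal S(\mathcal Tu)\Pi w$ has $Y$ seminorm
$$\lesssim\min(1,N_2/N_1)\,\|u_{N_1}\|_X\|w_{N_2}\|_X .$$
If $N_1\le N_2/8$, this contribution has frequency $\sim N_2$. We sum in $N_1$ and then square-sum in $N_2$.

If $N_1>N_2/8$, the contribution has frequency $\lesssim N_1$. Minkowski's inequality gives $\|\cdot\|_{Y^0}\le\|\cdot\|_Y$, so its $Y^s$ seminorm is $\lesssim(N_2/N_1)^{1-s}\|u_{N_1}\|_X\|w\|_{X^s}$. Summing in $N_2$ and then in $N_1$ proves (3.6).

In (3.7), let $u$ have frequency $N_3$ and the two factors $w$ have frequencies $N_1,N_2$. Only triples whose two largest frequencies are comparable contribute, and for these
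$$
N_3\min(N_1,N_2)\lesssim(N_{\min}/N_{\max})^{1/3}(N_1N_2N_3)^{2/3}.
$$
Apply (3.2) and Proposition 3.2, sum over the lowest frequency, and use Cauchy–Schwarz in the other two. ∎

## 4 The estimate on a cube

Let $\Gamma=[-4,4]^3$. In this section $\mathcal A$ is smooth on $[-4,4]^4$ and $U$ is defined by (1.1). We assume the Gauss constraint, and we assume (2.1) with an arbitrary smooth function in the third slot of $f$. Finally we assume that, for some $\eta\in(0,1]$ and $\Lambda\ge2$, and all $|t|\le4$,
$$
\begin{gathered}
\partial_jA_j=0,\qquad\|\partial_x\mathcal A\|_{L^2(\Gamma)}+\|\mathcal A\|_{L^6(\Gamma)}+\|U\|_{L^2(\Gamma)}+\|f\|_{L^2(\Gamma)}\le\eta,\\
y(t):=\|U\|_{H^1(\Gamma)}+\|f\|_{H^1(\Gamma)}\le\eta\Lambda .
\end{gathered}\tag{4.1}
$$
Fix $\chi\in C_c^\infty((-1,1)^4)$ with $\sum_{k\in\mathbb Z^4}\chi(\cdot-k)=1$, and let
$$\tilde\chi=\sum_{|k|_\infty\le2}\chi(2\,\cdot-k). \tag{4.2}$$
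Then $\tilde\chi=1$ on the support of $\chi$. Put $V=\chi U$ and $\tilde V=\tilde\chi U$. Write $V^\parallel=V-\Pi V$, and similarly $\tilde V^\parallel$. The norm in $L^p(\mathbb R^3)$ at a fixed time is denoted by $\|\cdot\|_p$.

**Lemma 4.1 (The localised equation).** *At each time,*
$$
\|V^\parallel\|_3+\|\tilde V^\parallel\|_3\lesssim\min(\eta,y),\qquad\|\partial_xV^\parallel\|_3\lesssim y. \tag{4.3}
$$
*Furthermore,*
$$
\mathsf L(\partial)V=-\mathcal S(\mathcal T\tilde V)\Pi V+\mathcal R,\qquad\|\mathcal R\|_2\lesssim\eta,\qquad\|\mathcal R\|_{H^1}\lesssim y . \tag{4.4}
$$

*Proof.* We use three standard facts about homogeneous multipliers on $\mathbb R^3$ that are smooth away from the origin.

- Those of degree $0$ are bounded on $L^3$.
- Those of degree $-1$ map $L^{3/2}$ to $L^3$.
- Those of degree $-k$, for $k=1,2$, have kernels $O(|x|^{k-3})$.

By Hardy's inequality, applied to an $H^1$ extension of $\mathcal A$,
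$$
\sup_{x\in\mathbb R^3}\int_\Gamma\frac{|\mathcal A(x')|^2}{|x-x'|^2}\,dx'\lesssim\eta^2. \tag{4.5}
$$

Let $\mathsf CU=(\operatorname{div}D,\operatorname{div}B,\operatorname{curl}P)$, with ordinary derivatives. The symbol of $\mathsf C$ has constant rank, and its kernel is the range of the symbol of $\Pi$. So $1-\Pi$ is a multiplier of degree $-1$ composed with $\mathsf C$. The Gauss constraint and the last two identities in (1.3) give
$$|\mathsf CV|+|\mathsf C\tilde V|\lesssim(1+|\mathcal A|)\,|U|\,1_\Gamma . \tag{4.6}$$
The right-hand side has $L^{3/2}$ norm $\lesssim\|U\|_{L^2(\Gamma)}$ and $L^3$ norm $\lesssim y$. This proves (4.3).

Let $r=\tilde\chi\mathcal A-\mathcal T\tilde V$. By (2.4),
$$
r=-\Delta^{-1}\partial_j\mathcal F_j(\tilde V^\parallel)-\Delta^{-1}\partial_j(\tilde\chi A_j\mathcal A)+\Delta^{-1}r'-\Delta^{-1}\partial_j\mathcal F_j(\Pi\tilde V_1).
$$
Here $\tilde V_1$ is the part of $\tilde V$ with $|\xi|<1$, and
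$$r'=(\partial_j\tilde\chi)\big(\mathcal F_j(U)+A_j\mathcal A+2\partial_j\mathcal A\big)+(\Delta\tilde\chi)\mathcal A .$$
We claim that
$$\|r\|_\infty+\|\partial_xr\|_3\lesssim\eta, \tag{4.7}$$
and check the four terms in turn.

- The first is a multiplier of degree $-2$ applied to $\mathsf C\tilde V$. Its supremum is controlled by (4.5), (4.6) and Cauchy–Schwarz, and its gradient by (4.3).
- The supremum of the second is controlled by (4.5), and its gradient by $\|\mathcal A\|_{L^6(\Gamma)}^2$.
- In the third, $r'$ is supported in $\Gamma$ and $\|r'\|_2\lesssim\eta$.
- For the fourth, we use that $|\xi|^{-1}\in L^2(\{|\xi|<1\})$, together with Bernstein's inequality.

Since $\tilde\chi=1$ on the support of $\chi$, the equation in (4.4) holds with
$$
\mathcal R=(\partial_\alpha\chi)\mathsf L^\alpha U+\chi f-\mathcal S(r)V-\mathcal S(\mathcal T\tilde V)V^\parallel .
$$
Sobolev's inequality gives $\|\mathcal T\tilde V\|_6\lesssim\eta$ and $\|\partial_x\mathcal T\tilde V\|_6+\|V\|_6\lesssim y$. The bounds on $\mathcal R$ follow from these, (4.3), (4.7) and Hölder's inequality. ∎

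The coefficient in (4.4) involves a wider cutoff than the unknown. We handle this by induction on the size of the cube.

**Lemma 4.2 (Space-time bound).** *There is $\delta_0>0$ such that, if $\eta\sqrt{\log\Lambda}\le\delta_0$, then*
$$
\|V\|_{X^{2/3}}^3+\|\tilde V\|_{X^{2/3}}^3\lesssim\eta\int_{-4}^4y^2\,dt .
$$

*Proof.* Suppose first that $\|\tilde V\|_Z\le c_0$, where $c_0$ is a small constant. The $X^s$ seminorms of $V$ are finite, because $V\in C_c^\infty$. So (3.1), (3.6), (4.4) and absorption give
$$\|V\|_{X^s}\lesssim\|V\|_{L^2_tH^s_x}+\|\mathcal R\|_{L^2_tH^s_x},\qquad s\in\{0,2/3\}.$$
By interpolation, the $H^{2/3}$ norms of $V$ and $\mathcal R$ are $\lesssim\eta^{1/3}y^{2/3}$. Hence
$$
\|V\|_{X^0}\lesssim\eta,\qquad\|V\|_{X^{2/3}}^3\lesssim\eta\int_{-4}^4y^2\,dt\lesssim\eta^3\Lambda^2. \tag{4.8}
$$
Using the first bound for $N\le\Lambda$ and the second for $N>\Lambda$, we find
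$$\|V\|_Z\le C_0\,\eta\sqrt{\log\Lambda}\le C_0\delta_0 . \tag{4.9}$$

Now call $(z,\rho)$ *admissible* if $\rho\in\{1,\frac12,\frac14,\dots\}$ and $z+\rho[-4,4]^4\subset[-4,4]^4$. The rescaled fields
$$(\mathcal A,U,f)^{z,\rho}=(\rho\mathcal A,\rho^2U,\rho^3f)(z+\rho\,\cdot) \tag{4.10}$$
satisfy all the assumptions of this section with the same $\eta$ and $\Lambda$, since every norm in (4.1) gains a factor of at most $\rho^{1/2}$. We claim that
$$\|\tilde\chi U^{z,\rho}\|_Z\le c_0\qquad\text{for all admissible }(z,\rho). \tag{4.11}$$
Since $U$ is smooth, $\|\tilde\chi U^{z,\rho}\|_Z\lesssim\|\tilde\chi U^{z,\rho}\|_{H^2(\mathbb R^4)}\to0$ as $\rho\to0$, uniformly in $z$. So (4.11) holds for all sufficiently small $\rho$.

Suppose that it holds at scale $\rho/2$. If $(z,\rho)$ is admissible, then so is $(z+\rho k/2,\rho/2)$ for $|k|_\infty\le2$. By (4.2) and (4.9),
$$
\|\tilde\chi U^{z,\rho}\|_Z\le C_1\max_{|k|_\infty\le2}\|\chi U^{z+\rho k/2,\,\rho/2}\|_Z\le C_1C_0\delta_0 .
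$$
Choosing $\delta_0=c_0/(C_0C_1)$ closes the induction.

Thus (4.8) holds for every admissible rescaling. The pair $(0,1)$ gives the bound for $V$. The pairs $(k/2,1/2)$ and (4.2) give the bound for $\tilde V$. ∎

**Corollary 4.3 (The cubic term on a cube).** *If $\eta\sqrt{\log\Lambda}\le\delta_0$, then for every interval $I$,*
$$
\Big|\int_I\!\int_{\mathbb R^3}\chi\,\big\langle\nabla_jU,Q_j(U,U)\big\rangle\Big|\lesssim\eta\int_{-4}^4y^2\,dt .
$$

*Proof.* At each time we make three replacements in the spatial integral.

1. We replace the integrand by $\langle\partial_jV,Q_j(\tilde V,\tilde V)\rangle$. The error is $\lesssim\int_\Gamma(1+|\mathcal A|)|U|^3\lesssim\|U\|_{L^2(\Gamma)}\|U\|_{L^6(\Gamma)}^2$.
2. We replace both factors $\tilde V$ by $\Pi\tilde V$. The error is $\lesssim\|\partial_xV\|_2\|\tilde V^\parallel\|_3\|\tilde V\|_{H^1}$.
3. We replace $V$ by $\Pi V$. The error is $\lesssim\|\partial_xV^\parallel\|_3\|\Pi\tilde V\|_2\|\Pi\tilde V\|_6$.

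By (4.1) and (4.3), each error is $\lesssim\eta y^2$. The remaining integral is controlled by (3.7) and Lemma 4.2. ∎

## 5 Proof of Theorem 1.1

### 5.1 Local existence and continuation

With $A_0=0$, supplement (2.1) by $\partial_tA_j=-E_j$ and $\partial_t\phi=\pi$. This is a semilinear symmetric hyperbolic system for $(A_j,\phi-\phi_\infty,U)$, whose polynomial nonlinearity vanishes at the origin. It has a unique maximal $H^\infty$ solution, which extends past any finite time up to which it is bounded in $L^\infty$. This follows from the energy and Moser estimates; see [14, Chapter 2].

The equations show that $B-(F_{23},F_{31},F_{12})$ and $P+\nabla\phi$ are independent of time, where $F$ is computed from $A$. So (1.1) persists. We then have
$$
\partial_t\big(\nabla\cdot D-J(\phi,\pi)\big)=-[E_j,D_j]-[H_j,B_j]+J(P_j,\psi_j)+J(\phi,\mathcal V'(\phi))=0,
$$
because $\mathsf M$ and $\mathsf a$ are symmetric, $J$ is antisymmetric, and $\mathcal V$ is invariant. So (1.2) holds. Pairing (2.1) with $U$ shows that $\mathcal E_0$ is conserved.

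Let $\varrho=|\phi|-|\phi_\infty|$, which lies in $L^2$. Kato's inequality $|\partial_x|u||\le|\nabla u|$ and Sobolev's inequality give $\|\varrho\|_6\lesssim1$ and $\|U\|_6\lesssim\mathcal E_1^{1/2}$. Since $\mathcal V$ is smooth and non-negative, $|\mathcal V'|^2\lesssim\mathcal V$ on bounded sets. Therefore
$$|f|\lesssim\mathcal V(\phi)^{1/2}+|\varrho|^3,\qquad|\nabla f|\lesssim(1+\varrho^2)|U|.$$
Consequently, whenever $\mathcal E_1\le\lambda^2$ with $\lambda\ge2$,
$$
\|U\|_2+\|f\|_2+\|\varrho\|_6\lesssim1,\qquad\|\nabla U\|_2+\|\nabla f\|_2\lesssim\lambda. \tag{5.1}
$$
By (2.3), we also have the crude bound
$$|\mathcal E_1'|\lesssim\lambda\|U\|_4^2+\lambda^2\lesssim\lambda^{5/2}. \tag{5.2}$$

**Lemma 5.1 (Continuation criterion).** *The solution extends past any finite time up to which $\mathcal E_1$ is bounded.*

*Proof.* If $\mathcal E_1$ is bounded, then $\varrho$ is bounded in $W^{1,6}$, so $\phi$ is bounded. Commuting (2.2) with $\nabla_k$ gives
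$$
\big|(\mathsf L(\partial)+\mathcal S(\mathcal A))\nabla_k\nabla_jU\big|\lesssim|U||\nabla U|+(1+|\phi|^2)\big(|\nabla U|+|U|^2\big).
$$
By the inequalities of Kato and Sobolev, the $L^2$ norm of the right-hand side is at most $C(1+\|\nabla^2U\|_2)$, where $C$ depends on $\sup\mathcal E_1$. The energy estimate and Gronwall's inequality bound $\|\nabla^2U\|_2$. Thus $|U|$ is bounded in $W^{1,6}\subset L^\infty$. Since $\partial_tA_j=-E_j$, the potential is bounded too. ∎

### 5.2 The growth of $\mathcal E_1$

All intervals below lie in the interval of existence.

**Lemma 5.2 (One time step).** *There is $c_1>0$ with the following property. Let $\lambda\ge2$ and $\lambda^{-1}\le\rho\le c_1/\log\lambda$. If $\mathcal E_1\le\lambda^2$ on $[t_0-4\rho,t_0+5\rho]$, then*
$$|\mathcal E_1(t_0+\rho)-\mathcal E_1(t_0)|\lesssim\rho^{1/2}\lambda^2 .$$

*Proof.* By (5.1), the term containing $f$ in (2.3) contributes $O(\rho\lambda^2)$. For the cubic term, rescale as in (4.10) with $z=(t_0,0)$, and drop the superscripts. This multiplies the space-time integral of the cubic term by $\rho^3$.

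Define the gauge-invariant density $d=|U|^2+|\nabla U|^2+|f|^2+|\nabla f|^2$, and let $\mathbb B_x$ be the closed ball of radius $7$ about $x$. For $-4\le t\le5$, (5.1) gives
$$
\|U\|_2+\|f\|_2+\sup_x\|\phi\|_{L^6(\mathbb B_x)}\lesssim\rho^{1/2},\qquad\int_{\mathbb R^3}d\lesssim\rho+\rho^3\lambda^2\lesssim\rho^3\lambda^2 .
$$

Fix $k=(k_0,k')\in\{0,1\}\times\mathbb Z^3$, and note that $k'+\Gamma\subset\mathbb B_{k'}$. If $c_1$ is small, Lemma A.1 provides a gauge on $[k_0-4,k_0+4]\times\mathbb B_{k'}$ in which $\partial_jA_j=0$ and $\|A_\alpha\|_{H^1}\lesssim\rho^{1/2}$. On $\mathbb B_{k'}$,
$$\|\partial_xu\|_{L^2}\lesssim\|\nabla u\|_{L^2}+\|A\|_{L^3}\|u\|_{L^6}.$$
For $u=\phi$ this gives $\|\partial_x\phi\|_{L^2}\lesssim\rho^{1/2}$. For $u=U$ and $u=f$ we absorb the last term by Sobolev's inequality, and obtain $y^2\lesssim\int_{\mathbb B_{k'}}d$.

So (4.1) holds on $k+[-4,4]^4$ with $\eta=C\rho^{1/2}$ and $\Lambda=\lambda$. For small $c_1$ we have $\eta\le1$ and $\eta\sqrt{\log\Lambda}\le\delta_0$. Corollary 4.3 gives
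$$
\Big|\int_0^1\!\!\int_{\mathbb R^3}\chi(\cdot-k)\big\langle\nabla_jU,Q_j(U,U)\big\rangle\Big|\lesssim\rho^{1/2}\int_{-4}^5\!\int_{\mathbb B_{k'}}d .
$$
Both sides are gauge invariant, so we may sum over $k$. The sum is $\lesssim\rho^{1/2}\rho^3\lambda^2$. Dividing by $\rho^3$ completes the proof. ∎

**Lemma 5.3 (An arbitrary time interval).** *If $\lambda\ge2$ and $\mathcal E_1\le\lambda^2$ on $[t_1,t_2]$, then*
$$
|\mathcal E_1(t_2)-\mathcal E_1(t_1)|\lesssim\Big((\log\lambda)^{-1/2}+(t_2-t_1)(\log\lambda)^{1/2}\Big)\lambda^2 .
$$

*Proof.* By subdividing, it suffices to prove the bound $(\log\lambda)^{-1/2}\lambda^2$ when $\ell:=t_2-t_1\le c_1/\log\lambda$. Cut the interval at the points
$$t_1+(5/6)^m\,\ell/2\quad\text{and}\quad t_2-(5/6)^m\,\ell/2,\qquad m\ge0 .$$
For each $m$ this produces two intervals of length $\rho_m=(5/6)^m\ell/12$, at distance at least $5\rho_m$ from both $t_1$ and $t_2$.

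By Lemma 5.2, the intervals with $\rho_m\ge\lambda^{-1}$ contribute $\lesssim\sum_m\rho_m^{1/2}\lambda^2\lesssim\ell^{1/2}\lambda^2$. The others have total length $O(\lambda^{-1})$, so they contribute $O(\lambda^{3/2})$ by (5.2). ∎

*Proof of Theorem 1.1.* Let $n_0$ be a large integer depending only on the constant in Lemma 5.3, and let
$$n_1=\max\big(n_0,\lceil\log(2+\mathcal E_1(0))\rceil\big).$$
For $n\ge n_1$, let $t_n$ be the first positive time, if there is one, at which $\mathcal E_1=\exp n$. For $n>n_1$, apply Lemma 5.3 on $[t_{n-1},t_n]$ with $\lambda^2=\exp n$. The increment of $\mathcal E_1$ is at least $\lambda^2/2$, so
$$t_n-t_{n-1}\gtrsim n^{-1/2}\ge\sqrt n-\sqrt{n-1}.$$
Hence $\sqrt n\le\sqrt{n_1}+Ct_n$, which gives (1.4) for positive times in the interval of existence. The same argument applies to negative times. By Lemma 5.1 the solution is global. ∎

## Appendix A. A Coulomb gauge depending smoothly on time

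Let $\mathbb B$ be a closed ball of radius $7$, with outward unit normal $n$. We realise $G$ as a group of orthogonal matrices and write $A^\gamma_\alpha=\gamma A_\alpha\gamma^{-1}-(\partial_\alpha\gamma)\gamma^{-1}$.

We use Uhlenbeck's theorem [19] in the following form. If a spatial connection $A\in H^1(\mathbb B)$ has curvature $B$ with $\|B\|_{L^2(\mathbb B)}$ sufficiently small, then there is $\gamma\in H^2(\mathbb B;G)$ such that
$$
\partial_jA^\gamma_j=0,\qquad n_jA_j^\gamma=0\ \text{ on }\partial\mathbb B,\qquad\|A^\gamma\|_{H^1(\mathbb B)}\lesssim\|B\|_{L^2(\mathbb B)} . \tag{A.1}
$$

**Lemma A.1 (Coulomb gauge on a cylinder).** *Let $I$ be a compact interval and let $A_\alpha$ be smooth on $I\times\mathbb B$. If $\eta:=\sup_{t\in I}\|F(t)\|_{L^2(\mathbb B)}$ is sufficiently small, then after a smooth gauge transformation*
$$\partial_jA_j=0\quad\text{and}\quad\|A_\alpha(t)\|_{H^1(\mathbb B)}\lesssim\eta\qquad\text{for all }\alpha\text{ and all }t\in I .$$

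*Proof.* For each $t$, take $\gamma(t)$ from (A.1), normalised to be the identity at the centre of $\mathbb B$. It solves the Neumann problem
$$\Delta\gamma=\partial_j(\gamma A_j)-A_j^\gamma\,\partial_j\gamma,\qquad\partial_n\gamma=\gamma\,n_jA_j .$$
The right-hand side of the equation lies in $L^3$, so $\gamma(t)\in W^{2,3}$. Iterating elliptic regularity shows that $\gamma(t)$ is smooth on $\mathbb B$.

The normalised gauge is unique. Suppose that $A'$ and $A''=(A')^h$ both satisfy the first two conditions in (A.1) and are small in $H^1$. Then $\partial_jh=hA'_j-A''_jh$, and $A'$, $A''$ are orthogonal to gradients. With $\bar h$ the mean of $h$,
$$
\|\partial_xh\|_{L^2}^2=\int_{\mathbb B}\big\langle(h-\bar h)A_j'-A_j''(h-\bar h),\partial_jh\big\rangle\lesssim\big(\|A'\|_{L^3}+\|A''\|_{L^3}\big)\|\partial_xh\|_{L^2}^2 .
$$
So $h$ is constant.

Next we prove smoothness in $t$. Fix $t_0$ and $m\ge2$, and let $\mathbb P$ be the $L^2(\mathbb B)$-orthogonal projection onto gradients. Consider the smooth map
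$$(t,b)\mapsto\mathbb P\big(A(t)^{\exp(b)\gamma(t_0)}\big),$$
defined for $b\in H^m(\mathbb B;\mathfrak g)$ of mean zero, with values in the gradients belonging to $H^{m-1}$. It vanishes exactly when the first two conditions in (A.1) hold. Its derivative in $b$ at $(t_0,0)$ is
$$b\mapsto-\partial_xb-\mathbb P[A(t_0)^{\gamma(t_0)},b].$$
This is a compact perturbation of an isomorphism, and it is injective because $\eta$ is small. By the implicit function theorem and uniqueness, $\gamma$ is a smooth $H^m$-valued function near $t_0$. Hence $\gamma$ is smooth on $I\times\mathbb B$.

Work in this gauge, and let $\bar A_0(t)$ be the spatial mean of $A_0$. A further transformation $h(t)$, independent of $x$ and solving $h'=h\bar A_0$, makes this mean zero and preserves (A.1). Now
$$E_j=\partial_jA_0-\partial_tA_j+[A_j,A_0],$$
and $\partial_tA$ is orthogonal to gradients. Pairing with $\partial_jA_0$ gives $\|\partial_xA_0\|_{L^2}\lesssim\eta+\eta\|A_0\|_{L^6}$. The Sobolev–Poincaré inequality completes the proof. ∎
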